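# A sharp Severi inequality with irregularity term, and Manetti's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every minimal complex surface of general type and maximal Albanese dimension satisfies $K^2\ge\min\{6\chi+2(q-3),\,4\chi+4(q-2)\}$. This implies Manetti's conjecture $K^2\ge 4\chi+4(q-3)$ and determines its equality case. It also gives the exact minimum of $K^2$ for every pair $(\chi,q)$ with $\chi\ge q-1$.

## 1. Introduction

Throughout, $X$ is a smooth minimal complex projective surface of general type whose Albanese map $\alpha$ is generically finite. We write $K=K_X$, $k=K^2$, and $\chi=\chi(\mathcal O_X)=p_g-q+1$.

### Previous results

Pardini [P] proved the Severi inequality $K^2\ge4\chi$. Manetti [M] had proved it for $K$ ample, and he conjectured that $K^2\ge4\chi+4(q-3)$ when $q\ge4$. The best results known to us are the following.

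* Lu and Zuo [LZ] proved
$$K^2\ge\min\{\tfrac92\chi,\ 4\chi+4(q-2)\}.\tag{1}$$
This gives the conjecture when $\chi\ge8(q-2)$. Conti [C] refined their results in the range $K^2<\frac92\chi$.
* Barja, Pardini and Stoppino [BPS] proved $K^2\ge5\chi$ when $\alpha$ is birational onto its image.
* For $K$ ample and $q\ge5$, Mendes Lopes and Pardini [MP] proved $K^2\ge4\chi+\frac{10}3q-8$. They obtained $K^2\ge 4\chi+4q-13$ if moreover $\alpha$ is not birational. They obtained $K^2\ge6\chi+2q-8$ if moreover $\alpha$ is unramified in codimension one and $X$ has no fibration onto a curve of genus $\ge2$.

### New results

**Theorem.** *Every minimal surface of general type and maximal Albanese dimension satisfies*
$$K^2\ \ge\ \min\{\,6\chi+2(q-3),\ \ 4\chi+4(q-2)\,\}.$$

**Corollary.**

1. *Manetti's conjecture holds: $K^2\ge4\chi+4(q-3)$. Equality holds if and only if $X$ is the product of a curve of genus $2$ and a curve of genus $q-2\ge2$.*
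2. *If $\chi\ge q-1$, that is, if $p_g\ge2q-2$, then $K^2\ge4\chi+4(q-2)$.*

Both terms of the minimum are sharp. The first is attained by the products in (1) of the Corollary and by the symmetric square of a non-hyperelliptic curve of genus $3$.

For the second, take the product of a curve of genus $q-1$ and an elliptic curve. Take a double cover branched along $2d$ fibres of the first projection and two fibres of the second, with $d\ge1$ (cf. [C]). Its minimal resolution has irregularity $q$, $\chi=q-2+d$ and $K^2=4\chi+4(q-2)$. So part (2) of the Corollary is optimal for every $q\ge2$ and every $\chi\ge q-1$.

On the remaining line $p_g=2q-3$ the Theorem gives $K^2\ge8\chi-2$. That line is the subject of the recent preprint [X], which we do not use, and we claim no priority there.

### Method

We follow Severi and Manetti in working with one-forms. Section 2 bounds $c_1^2-c_2=2K^2-12\chi$ from below, with an explicit error term coming from the ramification of $\alpha$. The new tool is an index computation for a relative de Rham complex on the canonical model. It requires no hypothesis on $K$ or on $\alpha$.

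Section 3 sharpens the estimates of [MP] for the Gauss and cotangent maps. Section 4 combines the two.

Besides (1), the inequality of [BPS], and standard facts on curves and rational double points, we use three results.

* **(Q1)** [MP, §2.1], deduced from Xiao's slope inequality. If $X$ has a fibration onto a curve of genus $\ge2$, then $K^2\ge4\chi+4(q-2)$, unless $X$ is a product of curves of genera $2$ and $q-2$.
* **(Q2)** [D] and Beauville's appendix to it. One has $K^2\ge2p_g$. One has $\chi\ge q-3$, with equality exactly for the products in (Q1).
* **(Q3)** [H, Theorem 4.1]. Let $\Gamma$ be a smooth curve of genus $g_0$ on a smooth projective surface, with $\Gamma^2>4g_0+4$. Then either $(g_0,\Gamma^2)=(1,9)$, or the surface is covered by rational curves $F$ with $F\Gamma=1$.

## 2. A lower bound for $c_1^2-c_2$

Let $\rho:X\to S$ be the map to the canonical model. The Albanese map factors through $S$. A curve on $X$ or $S$ is *contracted* if its image in $\operatorname{Alb}X$ is a point. The contracted curves have negative definite intersection matrix. We also write $K$ for the ample Cartier divisor $K_S$.

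Put $V=H^0(\Omega^1_{\operatorname{Alb}X})$. Let $\hat X\to X$ resolve the Gauss map, which sends a point to its tangent plane in $V^\vee$. Then $V$ generates a rank two bundle $\mathcal Q\subset\Omega^1_{\hat X}$. Define the *cotangent map* $\Phi$ and the number $s$ by
$$\Phi:\mathbb P(\mathcal Q)\to\mathbb P^{q-1},\qquad s=(\Phi^*\mathcal O(1))^3 .$$

Let $\Omega_S$ be the sheaf of Kähler differentials. Let $\mathcal F$ be the cokernel of $V\otimes\mathcal O_S\to\Omega_S$, modulo its largest subsheaf of finite length. Let $R$ be the cycle of $\mathcal F$. It is the fixed divisor on $S$ of the forms $\omega\wedge\omega'$ with $\omega,\omega'\in V$. Put
$$y=KR,\qquad t=y/k\in[0,1],\qquad \Lambda(t)=\max\Big\{\frac t5+\frac{17t^2}{25},\ \frac{5t^2}2-\frac t2\Big\}.$$

**Proposition A.** $\ 2k-12\chi\ \ge\ s-k\Lambda(t)$.

The proof occupies the rest of this section.

### 2.1. Weil divisors on $S$

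A *lift* of a Weil divisor $G$ on $S$ is an integral divisor $\tilde G$ on $X$ with $\rho_*\tilde G=G$. Put $\langle G\rangle=\max\tilde G^2$, the maximum being over all lifts.

Every lift satisfies $\chi(\mathcal O_X(\tilde G))\le\chi(\mathcal O_S(G))$. Equality holds for $\rho^*\mathcal O_S(G)/\text{torsion}$, since this sheaf is invertible, has direct image $\mathcal O_S(G)$, and has no higher direct image [AV]. Riemann–Roch therefore gives
$$\chi(\mathcal O_S(G))=\chi+\tfrac12(\langle G\rangle-KG),\qquad \chi(\mathcal O_G)=-\tfrac12(KG+\langle G\rangle)\quad(G\ge0).\tag{2}$$
Here $\mathcal O_G=\mathcal O_S/I_G$ with $I_G=\mathcal O_S(-G)$. This sheaf has no embedded points. For $G\ge0$, the effective lift defined by the ideal $I_G\mathcal O_X$ attains the maximum $\langle G\rangle$.

We have $\langle G\rangle=G^2-\sum_o\nu_o(G)$, summed over the singular points $o$ of $S$. Here $\nu_o(G)$ is the least norm in the coset of the root lattice determined by $G$. The standard values are:

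* $0$, if $G$ is Cartier at $o$;
* $i(l+1-i)/(l+1)$, for the class $i\in\{0,\dots,l\}$ at a point of type $\mathsf A_l$;
* at least $1$, for a nonzero class at a point of type $\mathsf D$ or $\mathsf E$.

By the Hodge index theorem, $\langle G\rangle\le(KG)^2/k$. If $G\ne0$ is supported on contracted curves, then $\langle G\rangle\le-1$. Finally, $\langle\cdot\rangle$ is additive on divisors with disjoint supports.

### 2.2. Normal forms

Let $D\subset S$ be an irreducible curve. At all but finitely many of its points there are analytic coordinates $(x,z)$, with $D=\{x=0\}$, in which $\mathcal F$ has one of the following forms.

If $D$ is not contracted, take for $z$ a primitive of a form in $V$. Then
$$\mathcal F=\Omega_S/(dz,\ x^mdx),\qquad m\ge0.\tag{3}$$

If $D$ is contracted, normalize the primitives of the forms in $V$ to vanish on $D$. Let $a\ge1$ be their least order along $D$, and choose $x$ so that one of them equals $x^a$. Then
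$$\mathcal F=\Omega_S/(x^{a-1}dx,\ x^pdz),\qquad p\ge a.\tag{4}$$

Let $E$ be the sum of all contracted curves on $S$. Summing over the curves of each type, put
$$A=\sum aD,\quad Z=A-E,\quad P_c=\sum pD,\quad R_n=\sum mD,\quad N=(R_n)_{\rm red}.$$
Then $R=P_c+Z+R_n$. We also put $P=P_c+R_n+N$.

Near a contracted curve $D$, the divisor of a general primitive is $A$ plus an effective divisor with no contracted component. Hence $AD\le0$.

Call a contracted curve $D\subset S$ a *tail* if $KD=1$ and $\langle D\rangle=-1$. For a tail $D$, let $\mathcal B_D$ be the set of its lifts of square $-1$, and let $b_D=|\mathcal B_D|$.

**Lemma 1.** *Distinct tails are disjoint. For a tail $D$:*

1. *$\sum_{B\in\mathcal B_D}B=b_D\,\rho^*D$ and $D^2=-1/b_D$;*
2. *$ZD\le0$;*
3. *if $G$ is a Weil divisor with $GD<0$, then $\langle G-D\rangle\ge\langle G\rangle+1$.*

*Proof.* Two distinct contracted cycles with $B^2=-1$ and $KB=1$ are not proportional. By negative definiteness they are orthogonal.

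The set $\mathcal B_D$ is stable under reflections in the $(-2)$-curves, so its sum is orthogonal to these curves. This proves (1). It also shows that distinct tails have intersection number zero, so they are disjoint.

Statement (2) is clear if $D$ meets no other contracted curve. Otherwise $b_D(E-D)D$ is a positive integer by (1). Thus $ED\ge0$, and $ZD=AD-ED\le0$.

For (3), take a lift with $\tilde G^2=\langle G\rangle$. By (1), some $B\in\mathcal B_D$ has $\tilde GB\le-1$. Then $(\tilde G-B)^2\ge\tilde G^2+1$. ∎

### 2.3. Two Euler characteristic computations

**Lemma 2.** $\ 2k-12\chi\ge s+\frac32y-\frac12\langle R\rangle+\chi(\mathcal F)$.

*Proof.* The sheaf $\Omega_S$ is torsion free, of projective dimension at most one. Serre duality gives
$$\chi(\Omega_S\otimes\omega_S)=\chi(T_S)-\operatorname{length}\mathcal Ext^1(\Omega_S,\mathcal O_S).$$
This length is the number of $(-2)$-curves on $X$. By [BW], $R^1\rho_*T_X$ has the same length and $\rho_*T_X=T_S$. Therefore
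$$\chi(\Omega_S\otimes\omega_S)=\chi(T_X)=2k-10\chi.$$

Three general forms in $V$ generate $\mathcal Q$ outside exactly $s$ points, and these points avoid any prescribed curve. Let $\mathcal G$ be the cokernel of the resulting map $\mathcal O_S^3\to\Omega_S$. Then $\mathcal G$ surjects onto $\mathcal F$, with kernel of finite length at least $s$.

The kernel of $\mathcal O_S^3\to\Omega_S$ is reflexive of rank one. Comparing first Chern classes shows that it is $\mathcal O_S(R-K)$. Twisting by $\omega_S$, we obtain
$$2k-10\chi=3\chi-\chi(\mathcal O_S(R))+\chi(\mathcal G\otimes\omega_S).$$
Now use (2) and $\chi(\mathcal G\otimes\omega_S)\ge s+\chi(\mathcal F)+y$. ∎

Let $\mathcal J$ be the image of $\Omega^2_S\to\omega_S\otimes\mathcal O_Z$. Let $\kappa$ be the number of connected components of $E$ disjoint from $N$. Put
$$h=h^0(I_{R_n+N+A}/I_P).$$

**Lemma 3.** $\ \chi(\mathcal F)\ge\chi(\mathcal O_P)-h-\kappa+\chi(\mathcal J)-K(P_c-Z)$.

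*Proof.* We work in the analytic topology. Exterior differentiation gives a complex in degrees $0,1,2$:
$$I_N/I_P\xrightarrow{\ d\ }\mathcal F\xrightarrow{\ d\ }\mathcal J .$$
The maps are well defined at general points of each curve, by (3) and (4). They are then well defined everywhere, because $\mathcal F$ and $\mathcal J$ have no sections with finite support.

The second map is surjective. Indeed, each germ of $S$ is a quasi-homogeneous hypersurface in $\mathbb C^3$. Let $H$ be the homotopy operator of its Euler vector field. A two-form $\sigma$ on $\mathbb C^3$ equals $dH\sigma+Hd\sigma$. The form $Hd\sigma$ restricts to zero on the smooth part of $S$, since the Euler field is tangent to $S$.

At a point where (3) holds, the complex is the bijection $(x)/(x^{m+1})\to(\mathcal O/x^m)\,dx$. At a point where (4) holds, integration in $z$ and then in $x$ shows that the complex is exact in degree one. At such a point the kernel of the first map has basis $1,x^a,\dots,x^{p-1}$.

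So the first cohomology sheaf has finite support. Outside a finite set, the kernel $\mathcal L$ of the first map is zero on $N$, and is a local system of rank $p-a+1$ on each contracted curve. The two hypercohomology spectral sequences give
$$\chi(I_N/I_P)-\chi(\mathcal F)+\chi(\mathcal J)\le h^0(\mathcal L)+h^2(\mathcal L).$$
We estimate three of these terms.

* The group $H^2(\mathcal L)$ is the compactly supported $H^2$ of the local systems above. Hence $h^2(\mathcal L)\le\sum(p-a+1)\le K(P_c-Z)$.
* A global section of $\mathcal L$ lies in $I_{R_n+N}/I_P$. Its restriction to $E$ is locally constant, and is zero on the connected components meeting $N$. If this restriction is zero, the local basis above shows that the section vanishes on $A$. Hence $h^0(\mathcal L)\le\kappa+h$.
* No component of $N$ is rational, so $\chi(\mathcal O_N)\le0$. Hence $\chi(I_N/I_P)\ge\chi(\mathcal O_P)$.

The lemma follows. ∎

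### 2.4. The sheaf $\mathcal J$

**Lemma 4.** *There is a number $\ell_1\ge0$ with $2\ell_1\le KZ$ and $5\ell_1\le K(Z+A)$ such that*
$$\chi(\mathcal J)\ge-\tfrac52KZ-\ell_1 .$$

*Proof.* Put $Y=Z_{\rm red}$. Choose a chain $0=Z_0<Z_1<\dots<Z$, adding one irreducible curve at each step. Add first all copies of those tails that are cuspidal rational curves.

Fix a step $Z_{i+1}=Z_i+D$. Let $\mathcal J_i\subset\omega_S\otimes I_{Z_i}/I_{Z_{i+1}}$ be the corresponding graded piece of $\mathcal J$. Put $M_i=I_{Z_i+Y}/I_{Z_{i+1}+Y}$. We claim that
$$\chi(\mathcal J_i)\ge\chi(M_i)-2KD.\tag{5}$$

Let $\bar\Omega_D=\Omega_D/\text{torsion}$, and let $j$ be the multiplicity of $D$ in $Z_i$. At a general point of $D$,
$$d(x^{j+1}u)\wedge\eta\equiv(j+1)x^ju\,dx\wedge\eta\pmod{x^{j+1}}.$$
Since $\mathcal J_i$ is torsion free on $D$, the rule $(f,\eta)\mapsto df\wedge\eta$ defines an $\mathcal O_D$-linear, generically bijective map
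$$M_i\otimes\bar\Omega_D\to\mathcal J_i.\tag{6}$$

Let $\mathcal M\subset\bar\Omega_D$ be the invertible subsheaf generated at each singular point by the differential of a general function, and equal to $\bar\Omega_D$ elsewhere. By (6), $\chi(\mathcal J_i)\ge\chi(M_i)+\deg\mathcal M$. If $g(D)$ is the geometric genus, then
$$\deg\mathcal M=2g(D)-2-\sum_{\text{branches}}(\text{multiplicity}-1),$$
and the sum is at most $p_a(D)-g(D)$.

By (2), $p_a(D)\le(KD+1)/2$. Hence $\deg\mathcal M\ge-2KD$, unless $KD=p_a(D)=1$ and $D$ is rational with one ordinary cusp $o$. This proves (5) except in that case.

In the exceptional case $D$ is a tail. By our ordering and Lemma 1, $Z_i=jD$ near $D$. Put $M^{(j)}=I_{jD}/I_{(j+1)D}$. Then $M_i\subset M^{(j+1)}$, and (6) extends to $M^{(j+1)}\otimes\bar\Omega_D$. It suffices to show that $\chi(\mathcal J_i)\ge\chi(M^{(j+1)})-2$.

*Suppose $(j+1)D$ is Cartier at $o$.* Then $M^{(j+1)}$ is invertible on $D$. The inequality follows from $\chi(\bar\Omega_D)=-2$ and $\chi(\mathcal O_D)=0$.

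*Suppose $(j+1)D$ is not Cartier at $o$.* We have $\sum_{o'}\nu_{o'}(D)=1+D^2<1$. By the list in §2.1, $o$ is the only point where $D$ is not Cartier, it has type $\mathsf A_l$, and $D$ has class $\pm1$ there. Thus $D^2=-1/(l+1)$, and $l+1$ does not divide $j+1$.

By (2), the function $n\mapsto\chi(\mathcal O_{nD})$ is affine between consecutive multiples of $l+1$. Hence $\chi(M^{(j)})=\chi(M^{(j+1)})$.

The image of $\Omega_S^2$ in $\omega_S$ is $\mathrm{Jac}\cdot\omega_S$, where $\mathrm{Jac}$ is the Jacobian ideal. So $\mathcal J_i$ contains $\mathrm{Jac}\cdot(\omega_S\otimes M^{(j)})$. Along $D\setminus\{o\}$ the surface $S$ is smooth, since $D$ is smooth and Cartier there. At the $\mathsf A_l$ point $o$, the ideal $\mathrm{Jac}$ contains two of the three coordinate functions. One of these has order $2$ or $3$ on the cusp. Therefore $\chi(\mathcal J_i)\ge\chi(M^{(j)})+1-3$, which completes the proof of (5).

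Summing (5) over all steps gives
$$\chi(\mathcal J)\ge\chi(\mathcal O_{Z+Y})-\chi(\mathcal O_Y)-2KZ.$$
Fix a connected component of $Y$, and let $\zeta\ge\epsilon\ge1$ be the degrees of $K$ on the corresponding parts of $Z$ and $Y$. This component contributes at most $1$ to $\chi(\mathcal O_Y)$. By (2), it contributes at least $1-\lceil(\zeta+\epsilon)/2\rceil$ to $\chi(\mathcal O_{Z+Y})$.

So we may take $\ell_1=\sum\big(\lceil(\zeta+\epsilon)/2\rceil-\zeta/2\big)$. A summand equals $\epsilon/2$ if $\zeta=\epsilon$, and is at most $(\epsilon+1)/2$ if $\zeta>\epsilon$. In both cases it is at most $\zeta/2$ and at most $(2\zeta+\epsilon)/5$. Since $2Z+Y\le Z+A$, the lemma follows. ∎

### 2.5. The number $h$

**Lemma 5.** *There is an integer $u$ with $0\le u\le K(P_c-A)$ such that*
$$\chi(\mathcal O_P)-h-\kappa-\tfrac12\langle R\rangle\ \ge\ -\tfrac12KP-\frac u6-\frac{y^2+(KP-u)^2}{2k}.$$

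*Proof.* We use computation sequences in the style of Laufer; compare Konno's chain-connected decomposition [Ko].

Let $\tilde P$ be the effective lift of $P$ from §2.1, so that $\tilde P^2=\langle P\rangle$. Let $G\le\tilde P$ be the strict transform of $R_n+N+A$. Then $\tilde P-G$ is supported on contracted curves, and $h\le h^0(\mathcal O_{\tilde P-G}(-G))$.

As long as some component $D$ of $\tilde P-G$ has $GD>0$, replace $G$ by $G+D$. This does not change $h^0(\mathcal O_{\tilde P-G}(-G))$. Call the final divisor $P_0$.

Next we write $\tilde P=P_0+B_1+B_2+\cdots$, with partial sums $P_i=P_{i-1}+B_i$. To build $B_i$, start with any irreducible component $B$ of $\tilde P-P_{i-1}$. Then, for as long as possible, add to $B$ a component $D$ of $\tilde P-P_{i-1}-B$ with $BD>0$.

By construction, each of $P_0,B_1,\dots,B_{i-1}$ has nonpositive degree on every component of $B_i$. Filtering $B_i$ in the order in which it was built gives
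$$h^0(\mathcal O_{B_i}(-P_{i-1}))\le1-P_{i-1}B_i .$$
On the other hand,
$$\chi(\mathcal O_P)=\chi(\mathcal O_{\tilde P})=\chi(\mathcal O_{P_0})+\sum_i\big(\chi(\mathcal O_{B_i})-P_{i-1}B_i\big).$$
Subtracting, and using $B_i^2\le-1$, we get
$$\chi(\mathcal O_P)-h\ge-\tfrac12\big(KP+P_0^2+\#\{i:B_i^2=-1\}\big).\tag{7}$$

Put $u=\sum KB_i$. Then $u\le K(P_c-A)$ and $KP_0=KP-u$. If $B_i^2=-1$, then $KB_i$ is odd. At most $u/3$ such indices have $KB_i\ge3$. For the others, $B_i\in\mathcal B_D$ for some tail $D$. Let $\beta_D$ be the number of indices with $B_i\in\mathcal B_D$.

Suppose $B\in\mathcal B_D$ occurs $\beta\ge1$ times among the $B_i$. Since $P_0B_i\le0$ and $B_iB_j\le0$ for all $i,j$, we have $\tilde PB\le-\beta$. For any other $B'\in\mathcal B_D$, the divisors $\tilde P\pm(B-B')$ are lifts of $P$. The maximality of $\tilde P^2$ gives $|\tilde P(B-B')|\le1$, so $\tilde PB'\le0$.

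Summing over $\mathcal B_D$, we get $PD\le-\beta_D/b_D=\beta_DD^2$ whenever $\beta_D>0$. As $R=P+Z-N$, Lemma 1(2) then gives $RD\le\beta_DD^2$.

Put $R'=R-\sum\beta_DD$. Repeated use of Lemma 1(3), with the disjointness of tails, gives
$$\langle R\rangle+\sum\beta_D\le\langle R'\rangle .$$

Both $R'$ and $\rho_*P_0$ are at least $A+N$, and both have support $E\cup N$. So each has $\kappa$ connected components consisting of contracted curves. By §2.1,
$$\langle R'\rangle\le \frac{y^2}k-\kappa,\qquad P_0^2\le\langle\rho_*P_0\rangle\le\frac{(KP-u)^2}k-\kappa.$$
Combining these inequalities with (7) proves the lemma. ∎

### 2.6. Proof of Proposition A

Put $n=KN$ and $\ell=\ell_1+u/6$. Then $KP=y+n-KZ$. The bounds on $\ell_1$ and $u$ give
$$0\le KP-u\le y+n-2\ell,\qquad 5\ell\le K(Z+P_c)\le y-n.$$

Add the inequalities of Lemmas 2–5. Apart from $-\ell$, the linear terms sum to
$$\tfrac32y-\tfrac12KP-\tfrac52KZ-K(P_c-Z)=KR_n-\tfrac n2\ge\tfrac n2 .$$
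Hence
$$s-(2k-12\chi)\le\ell-\frac n2+\frac{y^2+(y+n-2\ell)^2}{2k}.$$

The right side is convex in $(n,\ell)$ on the triangle $n,\ell\ge0$, $n+5\ell\le y$. Its values at the three vertices are
$$kt^2,\qquad k\Big(\frac t5+\frac{17}{25}t^2\Big),\qquad k\Big(\frac52t^2-\frac t2\Big).$$
The first is at most the second for $t\le\frac58$, and at most the third for $t\ge\frac13$. ∎

## 3. The Gauss and cotangent maps

In this section we assume that $r:=q-3\ge0$, that $p_g\ge4$, and that $X$ has no fibration onto a curve of genus $\ge2$.

**Lemma 6.** *Only countably many irreducible curves of $X$ lie in the zero set of some nonzero one-form.*

*Proof.* Suppose not. Abelian subvarieties are countable in number, so infinitely many of these curves generate, after translation, the same abelian subvariety $A'$.

The map $X\to\operatorname{Alb}X/A'$ contracts these curves, so its image has dimension at most one. The image generates the target, so our hypothesis gives $\dim\operatorname{Alb}X/A'\le1$. The forms in question all come from this quotient, so they are proportional. But a nonzero form cannot vanish on infinitely many curves. ∎

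Let $W$ be the image of $\bigwedge^2V$ in $H^0(K)$, and let $w=\dim W$. By the Castelnuovo–de Franchis theorem, $w\ge2q-3=2r+3$.

On $\hat X$, the space $W\subset H^0(\det\mathcal Q)$ is base point free. It defines the Gauss map $\hat X\to\Sigma\subset\mathbb P^{w-1}$, where $\Sigma$ parametrizes lines in $\mathbb P^{q-1}$. By Lemma 6, $\Sigma$ is a surface. Let $\delta$ be the degree of the Gauss map.

Let $C\subset\hat X$ be a general member of $|W|$. Let $g$ be its genus, and put $c=C^2=\delta\deg\Sigma$. The image of $C$ in $X$ has canonical degree $k-y$. The Hodge index theorem and adjunction give
$$c\le k(1-t)^2,\qquad g-1\le k(1-t)(1-t/2).\tag{8}$$

**Proposition B.**

1. *If $r=0$, then $g\ge7$. Moreover, either $c\ge4$ or $\alpha$ is birational onto its image.*
2. *If $r\ge1$ and $\delta=2$ or $\delta\ge4$, then $c\ge8r+4$ and $s\ge4r$.*
3. *Let $\delta=3$. If $r=1$, then $c\ge12$ and $s\ge3$. If $r=2$, then $c\ge18$ and $s\ge8$. If $r\ge3$, then $c\ge8r$ and $s\ge4r$.*
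4. *If $r\ge1$ and $\delta=1$, then $c\ge6r+2$, $g\ge7r+6$ and $s\ge(17r-2)/4$.*

The treatment of $\delta=2$, the bound $g\ge7r+6$ (which follows Debarre's method), and the use of Castelnuovo's bound come from [MP]. We include these arguments because we also need small values of $q$.

*Proof.* Let $\Sigma'$ be a resolution of $\Sigma$, and let $g_0$ be the genus of a general hyperplane section on $\Sigma'$. We begin with two remarks.

(a) If $\delta=2$, then $p_g(\Sigma')>0$. Indeed, the covering involution has an eigenspace of dimension $\ge2$ in $V$. The wedge of two independent forms in it is a nonzero invariant two-form.

(b) We have $H^1(K_{\hat X}+C)=0$, so the image of $H^0(K_{\hat X}+C)$ in $H^0(K_C)$ has dimension $g-q$. This image contains the product $H^0(K_{\hat X})|_C\cdot W|_C$.

**Proof of (1).** Here $\Sigma=\mathbb P^2$, so $c=\delta\ge3$ by (a). The Gauss map factors through $\alpha(X)$, which is not rational. So $\delta=3$ forces $\alpha$ to be birational.

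Suppose $H^0(K_{\hat X})|_C$ had dimension $2$. Then the canonical map would send $C$ onto a line. Two general points lie on such a curve, so the canonical image would be a plane, contrary to $p_g\ge4$. Hence this dimension is at least $3$, and (b) gives $g-3\ge3+2-1$.

**Setup for $r\ge1$.** Lemma 6 implies:

$(*)$ *$\Sigma$ is not covered by curves each of which parametrizes lines lying in one plane.*

In particular, $\Sigma$ is not covered by lines.

The image $T$ of $\Phi$ is nondegenerate in $\mathbb P^{r+2}$ and contains a two-dimensional family of lines. So it is a threefold, of some degree $d\ge r$. Let $\mu$ be the number of lines of the family through a general point of $T$. Then
$$s=\delta\mu d,\qquad\deg\Sigma\ge w-2\ge2r+1 .$$

Suppose $\mu=1$. Apply Bertini's theorem on the tautological $\mathbb P^1$-bundle over $\Sigma'$. It shows that a general curve section of $T$ in $\mathbb P^r$ is birational to a smooth curve $\Gamma=\{\omega_1\wedge\omega_2=0\}\subset\Sigma'$, which has genus $g_0$. If $L$ is the pullback of $\mathcal O_{\mathbb P^r}(1)$ to $\Gamma$, then $\omega_1$ and $\omega_2$ generate $\mathcal O_\Gamma(\Gamma)\otimes L^{-1}$.

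**Proof of (2).** The case $\delta\ge4$ is now immediate. If $\delta=2$, then by (a) the hyperplane series on a hyperplane section of $\Sigma'$ is special. So is $L$ when $\mu=1$. Clifford's theorem gives $\deg\Sigma\ge4r+2$, and $d\ge2r$ when $\mu=1$.

**Proof of (3).** Put $j=\min(g_0,r)$. Riemann–Roch and Clifford's theorem give $\deg\Sigma\ge2r+1+j$, and $d\ge r+j$ when $\mu=1$. So for every $\mu$,
$$c\ge6r+3+3j,\qquad s\ge3r+3j.$$

Since $\Sigma$ is not covered by lines, (Q3) gives $\deg\Sigma\le4g_0+4$ or $(g_0,\deg\Sigma)=(1,9)$. In either case $3j\ge2r-3$. This proves the assertions for $r\ge2$.

For $r=1$ we have $\deg\Sigma\ge4$, because a nondegenerate cubic surface in $\mathbb P^4$ is covered by lines.

**Proof of (4).** The curve $C$ maps birationally to $\mathbb P^{w-2}$, and $K_C-2C|_C$ is effective. Clifford's theorem gives $c\ge2w-4$. Castelnuovo's lemma then shows that products of two elements of $W|_C$ span a space of dimension at least $3w-6$. Clifford's theorem for $2C|_C$, together with (b), gives
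$$c\ge3w-7\ge6r+2,\qquad g\ge q+3w-6\ge7r+6.$$

*Case $\mu=1$.* Here $s=d$ and $g_0=g$. We have $r\ge2$, since $g>0$. Castelnuovo's bound reads
$$g\le\sum_{i\ge1}\max\{0,\ s-1-i(r-1)\}.$$
Suppose $4s\le17r-3$. For $r=2$ this gives $g\le15$, and for $r=3$ it gives $g\le25$. For $r\ge4$ only the terms with $i\le4$ contribute, so $g\le17r-7-10(r-1)=7r+3$. Each of these contradicts $g\ge7r+6$.

*Case $\mu\ge2$.* We show that $\mu\ge4$, and that $\mu=4$ implies $r=1$. This suffices, since $s\ge\mu r$.

We use the trace argument going back to Mumford, familiar from work on degrees of irrationality. Let $v_1,\dots,v_\mu$ be the directions of the lines through a general point $[\xi]\in T$.

For $\sigma\in\bigwedge^2V$, the trace of $\sigma$ under $\Phi$ is a holomorphic two-form on a resolution of $T$. Its pullback to $\mathbb P(\mathcal Q)$ comes from $\hat X$, so its kernel at $[\xi]$ contains every $v_i$. A two-form on a three-dimensional space with two independent kernel vectors is zero. So the trace vanishes.

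The $i$-th summand of the trace is $\sigma(\xi\wedge v_i)$ times the contraction of a volume form with $v_i$, up to a nonzero constant independent of $\sigma$. Hence
$$\sum_i\lambda_i\,v_i\otimes v_i=0,\qquad\text{with all }\lambda_i\ne0 .$$
So the distinct points $[v_i]\in\mathbb P^2$ fail to impose independent conditions on conics. This forces $\mu\ge4$. If $\mu=4$, it forces the $v_i$ to span only a plane $\Pi$.

Assume $\mu=4$. We finish with a classical computation from projective differential geometry. Work in an affine chart of $\mathbb P^{r+2}$, with flat connection $\nabla$. Regard the $v_i$ as local vector fields on $T$, scaled so that $v_3=v_1+v_2$.

Their integral curves are lines, so $\nabla_{v_i}v_i\in\Pi$. Put $v=[v_1,v_2]$. Then
$$\nabla_{v_1}v_2\equiv v/2,\qquad\nabla_{v_2}v_1\equiv-v/2\pmod\Pi .$$
If $v\in\Pi$ identically, then $\Pi$ is integrable and constant along its leaves. The leaves are then open subsets of planes, each containing infinitely many lines of the family. This contradicts $(*)$.

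So $v_1,v_2,v$ is a frame at a general point. The second fundamental form $\mathrm{II}$ of $T$ vanishes on $\Pi\times\Pi$. Applying $\nabla_v=[\nabla_{v_1},\nabla_{v_2}]$ to $v_i$ gives $\mathrm{II}(v,v_i)=-\frac12\mathrm{II}(v_i,v)$ for $i=1,2$. Hence $\mathrm{II}(v,v_i)=0$. Applying the same identity to $v$ now gives $\mathrm{II}(v,v)=0$. Thus $T$ is linear, and $r=1$. ∎

## 4. Proof of the Theorem

For $q=2$ the Theorem follows from (1). If $X$ fibres over a curve of genus $\ge2$, it follows from (Q1), since the exceptional products have $K^2=6\chi+2(q-3)$. If $p_g=q=3$, it follows from $K^2\ge2p_g$. So we may assume the hypotheses of Section 3.

Suppose the Theorem fails. Then $k\le6\chi+2r-1$ and $k\le4\chi+4r+3$. Put
$$k_0=8r+11,\qquad e=s-4r+2.$$
Proposition A gives
$$k\Lambda(t)\ge e,\qquad k(1-\Lambda(t))\le k_0-e=12r+9-s.\tag{9}$$
The function $\Lambda$ is strictly increasing. It equals $\frac t5+\frac{17}{25}t^2$ for $t\le\frac5{13}$, and $\frac52t^2-\frac t2$ for $t\ge\frac5{13}$.

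### Step 1: $t\le\frac12$

Suppose first that $r=0$ and $\alpha$ is birational. Then $5\chi\le k\le4\chi+3$ by [BPS], so $k\le15$. Since $g\ge7$, inequality (8) gives $t<\frac12$.

In all other cases, Proposition B gives $c\ge4$ if $r=0$, and gives $c\ge6r+2$ and $s\ge3r$ if $r\ge1$. Hence $\frac94c\ge12r+9-s$.

By (1) we have $k\ge\frac92\chi$, so $k\le9(k-4\chi)\le36r+27$. Thus $(1-t)^2\ge c/k\ge\frac8{63}$, which gives $t<0.644$.

Suppose $t>\frac12$. Then $t$ lies strictly between the roots $(10\pm\sqrt5)/19$ of $19t^2-20t+5$. Therefore
$$1-\Lambda(t)-\tfrac94(1-t)^2=-\tfrac14(19t^2-20t+5)>0 .$$
By (8), $k(1-\Lambda(t))>\frac94c\ge12r+9-s$. This contradicts (9).

### Step 2: a numerical criterion

Put
$$\varphi(t)=\frac{1-\Lambda(t)}{(1-t)(1-t/2)},\qquad \psi(t)=\frac{1-\Lambda(t)}{(1-t)^2}.$$
On $[0,\frac5{13}]$, the derivative $\varphi'$ has the sign of $65-118t+56t^2$, which is positive.

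On $[\frac5{13},\frac12]$ we have $\varphi\ge\varphi(\frac5{13})=\frac{139}{84}$. Indeed, $1-\Lambda(t)-\frac{139}{84}(1-t)(1-\frac t2)$ is concave there and nonnegative at both ends.

Since $\psi/\varphi$ is increasing, we conclude that
$$\varphi(t)\ge\varphi(\tau)\ \text{ and }\ \psi(t)\ge\psi(\tau)\qquad\text{for }0\le\tau\le\tfrac5{13},\ \ \tau\le t\le\tfrac12 .\tag{10}$$

For $0\le\eta\le\frac5{13}k_0$, define
$$U=\frac\eta5+\frac{17\eta^2}{25k_0},\qquad U_c=2\eta-\frac{\eta^2}{k_0},\qquad U_g=\frac{3\eta}2-\frac{\eta^2}{2k_0}.$$

**Claim.** *If $U\le e$, then $k_0-c\ge U_c$ and $k_0-(g-1)\ge U_g$.*

Put $\tau=\eta/k_0$, so that $U=k_0\Lambda(\tau)$. From (9) we get $\Lambda(t)\ge e/k_0$: use the first inequality if $k\le k_0$, and the second if $k\ge k_0$. Hence $t\ge\tau$. By (8), (9) and (10),
$$c\,\psi(\tau)\le k(1-\Lambda(t))\le k_0-e\le k_0(1-\Lambda(\tau)).$$
So $c\le k_0(1-\tau)^2=k_0-U_c$. The same argument with $\varphi$ gives $g-1\le k_0-U_g$. This proves the Claim.

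### Step 3: the cases

In the table, the second and third columns come from Proposition B. Each row contradicts the Claim.

| Case | $e\ge$ | Upper bound | $\eta$ | $U\le$ | Lower bound |
|---|---|---|---|---|---|
| $r=0$ | $2$ | $k_0-(g-1)\le5$ | $4$ | $1.79$ | $U_g>5.2$ |
| $\delta=1,\ r=1$ | $2$ | $k_0-(g-1)\le7$ | $5.15$ | $1.98$ | $U_g>7.02$ |
| $\delta=1,\ r\ge2$ | $\frac{r+6}4$ | $k_0-(g-1)\le r+6$ | $0.72(r+6)$ | $0.249(r+6)$ | $U_g>1.003(r+6)$ |
| $\delta\notin\{1,3\},\ r\ge1$ | $2$ | $k_0-c\le7$ | $5$ | $1.9$ | $U_c>8.6$ |
| $\delta=3,\ r=2$ | $2$ | $k_0-c\le9$ | $5$ | $1.63$ | $U_c>9.07$ |
| $\delta=3,\ r\ge3$ | $2$ | $k_0-c\le11$ | $6.1$ | $1.95$ | $U_c>11.1$ |

The third row uses $\eta/k_0\le\frac{16}{75}$ for $r\ge2$.

The only remaining case is $\delta=3$, $r=1$. Here $c\ge12$, and (9) gives $k\Lambda(t)\ge1$ and $k(1-\Lambda(t))\le18$.

Since $12\,\psi(\frac14)>18$, inequalities (8) and (10) force $t<\frac14$. Then $\Lambda(t)<0.0925$, so $k\le19$.

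By (8), the integer $y$ satisfies $(k-y)^2\ge12k$. So either $y\le2$, or $y=3$ and $k\ge18$. In both cases
$$k\Lambda(t)=y\Big(\frac15+\frac{17}{25}t\Big)\le0.94<1 .$$
This contradiction proves the Theorem. ∎

**Proof of the Corollary.** We have
$$6\chi+2(q-3)=4\chi+4(q-3)+2(\chi-q+3).$$
By (Q2), the last term is nonnegative, and it vanishes exactly for products with a curve of genus $2$. These products satisfy $K^2=4\chi+4(q-3)$, which proves (1). If $\chi\ge q-1$, the last term is at least $4$, which proves (2). ∎
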